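\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{prop}[theorem]{Proposition}
\newtheorem{cor}[theorem]{Corollary}
\newtheorem*{mainthm}{Theorem}
\theoremstyle{definition}
\newtheorem{defn}[theorem]{Definition}
\newtheorem{example}[theorem]{Example}
\newtheorem{rem}[theorem]{Remark}

\newcommand{\C}{\mathbb C}\newcommand{\Q}{\mathbb Q}\newcommand{\Z}{\mathbb Z}
\newcommand{\R}{\mathbb R}\newcommand{\PP}{\mathbb P}
\newcommand{\sG}{\mathsf G}\newcommand{\sT}{\mathsf T}\newcommand{\sM}{\mathsf M}
\newcommand{\sH}{\mathsf H}\newcommand{\sA}{\mathsf A}\newcommand{\sC}{\mathsf C}
\newcommand{\sU}{\mathsf U}\newcommand{\sV}{\mathsf V}\newcommand{\sN}{\mathsf N}
\newcommand{\sg}{\mathsf g}\newcommand{\sm}{\mathsf m}\newcommand{\sz}{\mathsf z}
\newcommand{\fg}{\mathfrak g}\newcommand{\ft}{\mathfrak t}\newcommand{\fm}{\mathfrak m}
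\newcommand{\BB}{\mathcal B}\newcommand{\XX}{\mathcal X}\newcommand{\YY}{\mathcal Y}
\newcommand{\KK}{\mathcal K}\newcommand{\LL}{\mathcal L}\newcommand{\FF}{\mathcal F}
\newcommand{\OO}{\mathcal O}
\DeclareMathOperator{\Ad}{Ad}\DeclareMathOperator{\ad}{ad}
\DeclareMathOperator{\Lie}{Lie}\DeclareMathOperator{\GL}{GL}
\DeclareMathOperator{\SL}{SL}\DeclareMathOperator{\Pic}{Pic}
\DeclareMathOperator{\Hilb}{Hilb}\DeclareMathOperator{\SSupp}{SS}

\title[Root valuations and affine Springer fibers]{Maximal Tori, Root Valuations, and the Homotopy Type of Affine Springer Fibers}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Suppose $K=\C((t))$, $\mathbf G$ is a connected reductive $K$-group, and $\gamma$ is a bounded regular semisimple element of its Lie algebra. Using Bruhat--Tits theory, we show that the homotopy type of each affine Springer fiber of $\gamma$ depends only on the maximal torus that centralizes $\gamma$ and on the valuations of the roots at $\gamma$. In particular, the integral homology of affine Springer fibers is locally constant on root valuation strata, as Goresky, Kottwitz, and MacPherson expected. As an application, we show that the Betti and Hodge numbers of the punctual Hilbert schemes of a plane curve singularity depend only on its embedded topological type.
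\end{abstract}

\maketitle

\section*{Introduction}

Suppose $K=\C((t))$ with valuation $\nu$, and $G$ is the group of $K$-points of a connected reductive $K$-group. A regular semisimple element $\gamma$ of the Lie algebra $\fg$ has two discrete invariants:
\begin{itemize}
\item the maximal torus $T$ that centralizes it, and
\item the function $\rho(\alpha)=\nu(\alpha(\gamma))$ on the absolute roots of $T$.
\end{itemize}
For each $s$, the roots with $\rho(\alpha)>s$ are the roots of a twisted Levi subgroup. So the pair $(T,\rho)$ amounts to a maximal torus, a chain of twisted Levi subgroups containing it, and a list of depths.

Tori and twisted Levi subgroups can be enumerated by Bruhat--Tits theory; for unramified ones over a local field this is the subject of DeBacker's paper \cite{DeB2}. Such lists are wanted in harmonic analysis, where one studies characters and orbital integrals one torus at a time. The orbital integral of a parahoric subalgebra counts fixed points in the building. Over $K$ these fixed points form a variety, the \emph{affine Springer fiber} of Kazhdan and Lusztig \cite{KL}:
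\[
\XX^P_\gamma=\{gP\in G/P \mid \Ad(g^{-1})\gamma\in\Lie(P)\},\qquad P\text{ a parahoric subgroup.}
\]
This paper asks how much of $\XX^P_\gamma$ is determined by the pair $(T,\rho)$.

The isomorphism class is not determined. In the example of Bernstein and Kazhdan \cite[Appendix]{KL}, the geometry of the fiber involves an elliptic curve whose modulus varies while $(T,\rho)$ stays fixed. Goresky, Kottwitz, and MacPherson \cite{GKM2} introduced the \emph{root valuation strata}, on which $(T,\rho)$ is constant, with the expectation that the homology is nevertheless locally constant along them. We prove this for every $G$ and $P$, and at the level of homotopy types. Let $\Lambda\subset T$ be the lattice of values at $t$ of the $K$-rational cocharacters of $T$.

\begin{mainthm}[Theorem~\ref{thm:homotopy}]
Suppose $\gamma$ and $\gamma'$ are bounded regular elements of $\Lie(T)$ with $\nu(\alpha(\gamma))=\nu(\alpha(\gamma'))$ for every root $\alpha$. Then $\XX^P_\gamma$ and $\XX^P_{\gamma'}$ are $\Lambda$-equivariantly homotopy equivalent. In any holomorphic family of such elements, the groups $H_i(\XX^P_\gamma,\Z)$ form local systems.
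\end{mainthm}

We deduce this from a more general statement, Theorem~\ref{thm:main}. It covers all Moy--Prasad lattices, and also the locally closed pieces of a fiber on which the reduction of $\gamma$ lies in a given nilpotent orbit.

The closest earlier results are the following. When $\rho$ is constant, the fibers are paved by affine bundles over smooth projective Hessenberg varieties \cite{GKM1}, and this determines their homology. For $\GL_n$, Piontkowski \cite{Pio} found pavings for certain nonconstant $\rho$, and Kivinen and Tsai \cite{KT} computed the weight polynomials in terms of Puiseux pairs. Also for $\GL_n$, Z.~Chen \cite{Chen} has announced a proof that the cohomology depends only on the root valuation datum; we do not use it. For general groups, Tsai \cite{Tsai} gave an inductive procedure that computes Shalika germs and numbers of points. The difficulty in passing from numbers of points to homology is that the fibers are singular, and no paving is known when $\rho$ is not constant.

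Our proof is local and avoids pavings. It rests on three ideas that come from elsewhere. The first is to move a point of the building along the cocharacter of an $\mathfrak{sl}_2$-triple. This is the ``descent and recovery'' of DeBacker \cite{DeB1}, which builds on work of Waldspurger. The second is descent to a twisted Levi subgroup, as in Kim and Murnaghan \cite{KM}. These two also drive Tsai's procedure. We carry them out for sheaves and in families, and we observe that the sheaves so produced on Moy--Prasad quotients have Fourier transforms supported on the nilpotent cone. The third idea, familiar from character sheaves on Lie algebras \cite{Mir}, is that such sheaves are locally constant along Jordan classes. This is what allows the leading term of $\gamma$ to vary.

We do not prove the purity conjecture of Goresky, Kottwitz, and MacPherson, and we work only with residue field $\C$.

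The paper is arranged as follows. Section~\ref{sec:notation} fixes notation. Section~\ref{sec:graded} treats the finite-dimensional problem over the residue field. Section~\ref{sec:families} introduces families of fibers and sheaves on them. Section~\ref{sec:descent} descends to a twisted Levi subgroup, and Section~\ref{sec:constancy} proves local constancy. In Section~\ref{sec:homotopy} we pass from homology to homotopy. Section~\ref{sec:apps} gives applications to reduction types, Springer representations, and plane curves. The last of these confirms the topological invariance predicted for punctual Hilbert schemes by the conjecture of Oblomkov, Rasmussen, and Shende \cite{ORS}.

\section{Notation}\label{sec:notation}

\subsection{Fields, groups, tori}
We normalize $\nu$ by $\nu(t)=1$ and extend it to $\bar K$. Complex algebraic groups and their Lie algebras are written in sans serif type.

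Suppose $\sG$ is a connected reductive complex group, $\sT$ is a maximal torus of $\sG$, and $\sigma$ is an automorphism of $\sG$ of finite order that preserves $\sT$. Choose $l$ with $\sigma^l=1$. Put $E=\C((t^{1/l}))$ and $R=\C[[t^{1/l}]]$. We replace $l$ by a multiple whenever convenient. Let $\dot\sigma$ act on $\sG(E)$ by $\sigma$ on $\sG$ and by $t^s\mapsto e^{-2\pi is}t^s$ on $E$. This defines a $K$-form of $(\sG,\sT)$ with groups of $K$-points $G=\sG(E)^{\dot\sigma}$ and $T=\sT(E)^{\dot\sigma}$. The Lie algebra $\fg$ of $G$ consists of the Laurent series $\sum X_st^s$ with $X_s\in\sg$ and $\sigma X_s=e^{2\pi is}X_s$. Write $\ft$ for the Lie algebra of $T$.

\begin{lemma}
Every pair consisting of a connected reductive $K$-group and a maximal $K$-torus arises in this way.
\end{lemma}

\begin{proof}
The group $\operatorname{Aut}(\sG,\sT)$ is an extension of the automorphism group $\Omega$ of the root datum by a torus. Every $K$-torus has trivial $H^1$. So a form of $(\sG,\sT)$ is determined by its class in $H^1(K,\Omega)$, that is, by an element of $\Omega$ of finite order up to conjugacy. The Tits group and the pinned automorphisms generate an extension of $\Omega$ by a finite group. Any lift $\sigma$ of our element to this extension has finite order.
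\end{proof}

Let $\Phi=\Phi(\sG,\sT)$ and $\Lambda=\{\mu(t)\mid\mu\in X_*(\sT)^\sigma\}$. An element $\gamma=\sum\gamma_st^s$ of $\ft$ is \emph{bounded} provided that $\gamma_s=0$ for $s<0$. For $\rho\colon\Phi\to\Q_{\geq0}$ set
\[
\ft_\rho=\{\gamma\in\ft\text{ bounded}\mid\nu(\alpha(\gamma))=\rho(\alpha)\text{ for all }\alpha\in\Phi\},\qquad \ft'_\rho=\ft_\rho\cap[\fg,\fg].
\]
We consider only those $\rho$ for which $\ft_\rho\neq\emptyset$.

\begin{defn}
Suppose $B$ is a complex manifold. A \emph{family in $\ft_\rho$ over $B$} is a map $\gamma\colon B\to\ft_\rho$ all of whose coefficients $\gamma_s$ are holomorphic.
\end{defn}

\begin{rem}\label{rem:line}
Any two elements $\gamma,\gamma'$ of $\ft_\rho$ lie in an algebraic family with connected base. Indeed, $\gamma+b(\gamma'-\gamma)\in\ft_\rho$ for all but finitely many $b\in\C$.
\end{rem}

\subsection{Buildings}\label{sec:buildings}
The enlarged building $\BB(G)$ is the set of $\dot\sigma$-fixed points in $\BB(\sG(E))$ \cite{Pra}. Let $o$ be the origin, whose stabilizer in $\sG(E)$ is $\sG(R)$. For $x\in\BB(G)$ we denote by $G_x$ the full stabilizer of $x$, by $G_{x,0}$ the parahoric subgroup, and by $G_{x,0^+}$ its pro-unipotent radical. The Moy--Prasad lattices are $\fg_{x,r}$ and $\fg_{x,r^+}$. Put
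\[
\sG_x=G_x/G_{x,0^+},\qquad \sV_{x,r}=\fg_{x,r}/\fg_{x,r^+}.
\]
The group $\sG_x$ is reductive but may be disconnected.

A maximal torus $\sA$ of $\sG^\sigma$ gives a maximal split torus of $G$, with apartment $X_*(\sA)\otimes\R$ based at $o$. We call $x$ \emph{standard} provided that $x\in X_*(\sA)\otimes\Q$ for some such $\sA$. Every rational point of $\BB(G)$ is $G$-conjugate to a standard point.

Suppose $x$ is standard and $r\in\Q$. We recall the usual description of the objects above; compare \cite[\S4]{RY}. If $X\in\sg$ has weight $\beta$ under $\sA$ and $Xt^s\in\fg$, give $Xt^s$ the \emph{$x$-degree} $s+\langle\beta,x\rangle$. Then $\fg_{x,r}$ is the closed span of the vectors of $x$-degree at least $r$, and $G_{x,0^+}=\exp\fg_{x,0^+}$. For suitable $l$ we have $x=t^{-x}o$ and $\fg_{x,r}=\fg\cap t^r\Ad(t^{-x})\sg(R)$. Put $\sigma_x=\sigma\circ\operatorname{Int}(\exp(2\pi ix))$, an automorphism of finite order. Setting $t=1$ in the vectors of degree $r$ identifies $\sV_{x,r}$ with the $e^{2\pi ir}$-eigenspace of $\sigma_x$ in $\sg$. The map $h\mapsto t^{-x}ht^x$ identifies $\sG^{\sigma_x}$ with a complement to $G_{x,0^+}$ in $G_x$, and hence with $\sG_x$.

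If $x$ and $gx$ are both standard, then $\Ad(g)$ preserves brackets and commutes with multiplication by $t$. It therefore induces an isomorphism between the two gradings of the Lie algebra $\sg$.

If $Q$ is the preimage in $G_x$ of an algebraic subgroup of $\sG_x$, then $G/Q$ is an ind-variety. It is ind-projective when $Q$ contains an Iwahori subgroup \cite{PR}. We always use the classical topology.

\subsection{Sheaves}
Sheaves are sheaves of abelian groups, with no finiteness condition.

\begin{defn}
Suppose $\pi\colon\YY\to B$ is a map from a finite-dimensional complex analytic space to a complex manifold. A sheaf $\FF$ on $\YY$ is \emph{steady} provided that every $R^i\pi_!\FF$ is locally constant.
\end{defn}

On a manifold, locally constant sheaves are closed under kernels, cokernels, and extensions. The long exact sequence and the Leray spectral sequence thus give two rules.
\begin{itemize}
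\item[(S1)] If two terms of a short exact sequence are steady, then so is the third.
\item[(S2)] If $q\colon\YY'\to\YY$ is a map over $B$ and every $R^iq_!\FF$ is steady, then $\FF$ is steady.
\end{itemize}

\section{Graded Lie algebras over the residue field}\label{sec:graded}

In this section $\theta$ is an automorphism of $\sG$ of finite order, $\sH=\sG^\theta$, and $\sV\subset\sg$ is the eigenspace of $\theta$ for an eigenvalue $\zeta$. We will apply the results with $\theta=\sigma_x$ and $\sV=\sV_{x,r}$. Fix a nondegenerate symmetric form on $\sg$ that is invariant under $\sG$ and $\theta$. It identifies $\sV^*$ with the $\zeta^{-1}$-eigenspace. An element of $\sg$ is \emph{nilpotent} if it lies in $[\sg,\sg]$ and is $\ad$-nilpotent.

We use two results of Vinberg \cite{Vin1,Vin2}. First, the intersection of $\sV$ with a $\sG$-orbit is a finite union of $\sH$-orbits, each open and closed in that intersection. In particular $\sV$ has finitely many nilpotent $\sH$-orbits. Second, every nilpotent $e\in\sV$ belongs to an $\mathfrak{sl}_2$-triple $(e,h,f)$ with $h\in\Lie(\sH)$ and $f\in\sV^*$. We allow the zero triple.

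\subsection{Two spaces attached to a nilpotent element}\label{sec:two}
Fix such a triple. Let $\lambda$ be the cocharacter of $\sH$ with derivative $h$, and let $\sC$ be the centralizer of the triple in $\sH$. Let $\sU^+$ and $\sU^-$ be the unipotent subgroups of $\sH$ corresponding to the positive and the negative weights of $\lambda$. Let $\sV^+$ be the sum of the weight spaces in $\sV$ of weight greater than $2$, and $\sV^-$ the sum of those of weight less than $2$. The group $\sC\sU^\pm$ preserves $e+\sV^\pm$, so we have $\sH$-equivariant maps
\[
q^\pm\colon \sH\times^{\sC\sU^\pm}(e+\sV^\pm)\longrightarrow\sV,\qquad [g,v]\mapsto\Ad(g)v.
\]
Since $\pi_0(\sC\sU^\pm)=\pi_0(\sC)$, a $\pi_0(\sC)$-module $L$ defines an equivariant local system on $\sH/\sC\sU^\pm$. Let $\LL^\pm$ be its pullback to the source of $q^\pm$.

\begin{lemma}\label{lem:orbits}
\begin{enumerate}
\item The map $q^+$ is an isomorphism onto the orbit $\sH\cdot e$. Every equivariant sheaf on this orbit is $\LL^+$ for some $L$.
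\item If $e'$ is a nilpotent element in the image of $q^-$, then either $e'\in\sH\cdot e$ or $\dim(\sG\cdot e')>\dim(\sG\cdot e)$.
\end{enumerate}
\end{lemma}

\begin{proof}
By the representation theory of $\mathfrak{sl}_2$, the map $\ad(e)\colon\Lie(\sU^+)\to\sV^+$ is surjective. So $\sU^+\cdot e$ is open in $e+\sV^+$. It is also closed, because $\sU^+$ is unipotent. Hence $\sU^+\cdot e=e+\sV^+$. The centralizer of $e$ in $\sG$ is the semidirect product of the centralizer of the triple and a unipotent group on which $\lambda$ has positive weights. Both factors are $\theta$-stable. So the centralizer of $e$ in $\sH$ is the semidirect product of $\sC$ and a connected subgroup of $\sU^+$. This proves (1).

For (2) we may assume $e'\in e+\sV^-$. Then $a^2\Ad(\lambda(a)^{-1})e'\to e$ as $a\to0$. The orbit $\sH\cdot e'$ is stable under scalars, since $e'$ lies in a triple as above. Thus $e$ lies in its closure. If $\dim(\sG\cdot e')\leq\dim(\sG\cdot e)$, it follows that $e\in\sG\cdot e'$. Since $\sH\cdot e'$ is closed in $\sG\cdot e'\cap\sV$, we get $e\in\sH\cdot e'$.
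\end{proof}

\subsection{Admissible sheaves}
Suppose $\sm$ is a $\theta$-stable Levi subalgebra of $\sg$ with center $\sz$. Let $\sz^\circ$ be the set of elements of $\sz\cap\sV$ whose centralizer in $\sg$ is $\sm$.

\begin{defn}
An $\sH$-equivariant sheaf on $\sV$ is \emph{admissible} provided that its restriction to $\sz^\circ+e'$ is locally constant for every $\theta$-stable Levi subalgebra $\sm\neq\sg$ and every nilpotent $e'\in\sm\cap\sV$.
\end{defn}

\begin{example}\label{ex:adm}
A constant sheaf, with any equivariant structure, is admissible. So is an equivariant sheaf supported on the nilpotent cone, because $\sz^\circ+e'$ contains no nilpotent element.
\end{example}

The map $q^-$ is usually not proper, so the next result is not a consequence of smoothness.

\begin{prop}\label{prop:adm}
The sheaves $R^iq^-_!\LL^-$ are admissible.
\end{prop}

\begin{proof}
Put $F=Rq^-_!\LL^-$. We bound its microsupport $\SSupp(F)\subset\sV\times\sV^*$ in the sense of \cite{KS}, using the real part of our form to identify cotangent spaces.

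A real number $a>0$ acts on the source of $q^-$ by
\[
[g,v]\mapsto[g\lambda(a),\,a^2\Ad(\lambda(a)^{-1})v].
\]
This action preserves $\LL^-$ and covers multiplication by $a^2$ on $\sV$. So $F$ is conic. The stalk at $\xi\in\sV^*$ of its Fourier--Sato transform \cite[\S3.7]{KS} is
\[
R\Gamma_c\bigl(\{[g,v]\mid\operatorname{Re}\langle v,\Ad(g^{-1})\xi\rangle\leq0\},\,\LL^-\bigr).
\]
An element of $\sV^*$ that vanishes on $\sV^-$ has only weights $\leq-2$, and so is nilpotent. Hence, if $\xi$ is not nilpotent, every fiber of the displayed set over $\sH/\sC\sU^-$ is a closed real half-space on which $\LL^-$ is constant. A closed half-space has no compactly supported cohomology, so the stalk vanishes. The transform is therefore supported on the nilpotent cone. A conic complex and its transform have the same microsupport \cite[Theorem~5.5.5]{KS}. So $\xi$ is nilpotent for every $(X,\xi)\in\SSupp(F)$.

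Since $F$ is equivariant, such a $\xi$ also annihilates $[\Lie(\sH),X]$. As $[X,\xi]\in\Lie(\sH)$, this says that $[X,\xi]=0$.

Now fix $\sm$, and let $\Omega$ be the open set of $X\in\sm\cap\sV$ for which $\ad(X)$ is invertible on $\sm^\perp$. If $X\in\Omega$ and $(X,\xi)\in\SSupp(F)$, then $[X,\xi]=0$ forces $\xi\in\sm$. The conormal space of $\Omega$ in $\sV$ is $\sm^\perp\cap\sV^*$. So the inclusion of $\Omega$ is noncharacteristic for $F$. By \cite[Proposition~5.4.13]{KS}, every covector in $\SSupp(F|_\Omega)$ is a nilpotent element of $\sm\cap\sV^*$. It lies in $[\sm,\sm]$, and so annihilates $\sz$. By \cite[Proposition~5.4.5]{KS}, the cohomology sheaves of $F|_\Omega$ are locally constant on the fibers of the projection $\Omega\to[\sm,\sm]\cap\sV$. The fiber over a nilpotent element $e'$ is $\sz^\circ+e'$.
\end{proof}

\begin{example}
Let $\sG=\SL_2$ and let $\theta$ be conjugation by $\operatorname{diag}(1,-1)$. Let $\sV$ be the space of antidiagonal matrices, with upper entry $u$ and lower entry $v$. For $e=(1,0)$, the map $q^+$ is the inclusion of $\{u\neq0,\ v=0\}$, and $q^-$ is the inclusion of $\{u\neq0\}$. The sheaf $q^-_!\Z$ is constant on the set $\{uv\neq0\}$ of nonzero semisimple elements.
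\end{example}

\section{Families of affine Springer fibers}\label{sec:families}

Suppose $\gamma$ is a family in $\ft'_\rho$ over $B$, the point $x$ is standard, and $r\in\Q$. Define
\[
\XX_\gamma(x,r)=\{(b,gG_x)\in B\times G/G_x\mid\Ad(g^{-1})\gamma(b)\in\fg_{x,r}\}.
\]
Its fiber over $b$ is the set of $y\in G\cdot x$ with $\gamma(b)\in\fg_{y,r}$. The following is a uniform version of a finiteness result in \cite{KL}.

\begin{lemma}\label{lem:bounded}
There is a projective subvariety $Y$ of $G/G_x$, depending only on $(\rho,x,r)$, such that $\XX_\gamma(x,r)\subset B\times\Lambda Y$. The space $\XX_\gamma(x,r)$ is a finite-dimensional analytic space. The group $\Lambda$ acts freely and properly on it, and the quotient is proper over $B$.
\end{lemma}

\begin{proof}
Suppose $y\in G\cdot x$ and $\gamma(b)\in\fg_{y,r}$. By the Iwasawa decomposition over $E$ we may write $y=au\cdot o$ with $a\in\sT(E)$ and $u=\exp(\sum_{\alpha>0}u_\alpha X_\alpha)$, where the $X_\alpha$ are root vectors. Then $\Ad(u^{-1})\gamma(b)\in t^r\sg(R)$. The $\alpha$-coordinate of this element is $\alpha(\gamma(b))u_\alpha$ plus a universal polynomial in the $\beta(\gamma(b))$ and the $u_\beta$ with $\beta$ of smaller height. By induction on the height, the $\nu(u_\alpha)$ are bounded below in terms of $\rho$ and $r$. So $y$ lies within a bounded distance of the apartment of $\sT$ over $E$.

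The point of that apartment nearest to $y$ is fixed by $\dot\sigma$, and $\Lambda$ acts cocompactly on the $\dot\sigma$-fixed part of the apartment. Thus a $\Lambda$-translate of $y$ lies in a fixed ball about $o$. The points of $G\cdot x$ in this ball lie in a finite union $Y$ of Schubert varieties.

Any bounded subset of the building meets only finitely many $\Lambda$-translates of $Y$. So $\Lambda Y$ is locally of finite type and $\Lambda$ acts properly on it. The action is free because $\Lambda$ has no torsion. Finally, $\XX_\gamma(x,r)$ is a closed analytic subset of $B\times\Lambda Y$.
\end{proof}

Replacing $G_x$ by $G_{x,0^+}$ in the definition gives a principal $\sG_x$-bundle $\tilde\XX\to\XX_\gamma(x,r)$. Reducing $\Ad(g^{-1})\gamma(b)$ modulo $\fg_{x,r^+}$ gives an equivariant map $\tilde\XX\to\sV_{x,r}$, the \emph{reduction map}.

\begin{defn}
Suppose $\KK$ is a $\sG_x$-equivariant sheaf on $\sV_{x,r}$. We denote by $\KK_\gamma$ the sheaf on $\XX_\gamma(x,r)$ obtained by pulling $\KK$ back to $\tilde\XX$ and descending.
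\end{defn}

The functor $\KK\mapsto\KK_\gamma$ is exact. When $\Phi\neq\emptyset$ we put $d=\min_{\alpha\in\Phi}\rho(\alpha)$.

\begin{lemma}\label{lem:depth}
Suppose $\Phi\neq\emptyset$. If $r>d$, then $\XX_\gamma(x,r)$ is empty. If $r<d$, then the reduction map takes values in the nilpotent cone.
\end{lemma}

\begin{proof}
At a point of $\tilde\XX$, the element $t^{-r}\Ad(t^xg^{-1})\gamma(b)$ lies in $[\sg,\sg](R)$, and its image in $\sg$ is the value of the reduction map. Its nonzero eigenvalues in the adjoint representation are the $t^{-r}\alpha(\gamma(b))$. They must be integral, so $r\leq d$. If $r<d$, they all reduce to zero.
\end{proof}

\section{Descent to a twisted Levi subgroup}\label{sec:descent}

In this section we suppose $\Phi\neq\emptyset$ and study the level $r=d$. Since $\gamma(b)\in[\fg,\fg]$, its leading term is $\gamma_d(b)t^d$. The centralizer $\sM$ of $\gamma_d(b)$ in $\sG$ has roots $\{\alpha\mid\rho(\alpha)>d\}$. It is a proper $\sigma$-stable Levi subgroup, and it does not depend on $b$. The triple $(\sM,\sT,\sigma)$ defines a twisted Levi subgroup $M$ of $G$, with Lie algebra $\fm$ and with the same lattice $\Lambda$. We regard $\BB(M)$ as a subset of $\BB(G)$, with the same origin.

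Write $\gamma=z+\delta$ with $z$ central in $\fm$ and $\delta\in[\fm,\fm]$. Then $z$ has leading term $\gamma_dt^d$, and $\delta$ is a family for $\sM$ with constant root valuations, all greater than $d$.

\begin{example}
Let $\sG=\GL_4$, and let $T$ be the multiplicative group of $\C((t^{1/4}))$. The elements $at^{3/2}+bt^{7/4}$ with $ab\neq0$ form a family. The function $\rho$ is $3/2$ on eight roots and $7/4$ on four. Here $d=3/2$, $M=\GL_2(\C((t^{1/2})))$, and $\delta=bt^{7/4}$.
\end{example}

The next lemma is a form of a result of Kim and Murnaghan \cite{KM}.

\begin{lemma}\label{lem:inM}
Suppose $x$ is standard, $y\in G\cdot x$, and $b\in B$. Then $\gamma(b)\in\fg_{y,d}$ if and only if $y\in\BB(M)$ and $\delta(b)\in\fm_{y,d}$.
\end{lemma}

\begin{proof}
Suppose $\gamma(b)\in\fg_{y,d}$. Choose a parabolic subgroup $\sM\sN$ of $\sG$, and write $y=mu\cdot o$ with $m\in\sM(E)$ and $u\in\sN(E)$. Put $X=t^{-d}\Ad(m^{-1})\gamma(b)$. Then $\Ad(u^{-1})X$ lies in $\sg(R)$, and so does its Levi component $X$. The eigenvalues of $\ad(X)$ on $\Lie(\sN)$ are units. Hence $u\mapsto\Ad(u^{-1})X-X$ is an isomorphism of $R$-schemes from $\sN$ to $\Lie(\sN)$. It follows that $u\in\sN(R)$. So $y=m\cdot o$ lies in $\BB(\sM(E))^{\dot\sigma}=\BB(M)$.

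For $y\in\BB(M)$ we have $\fg_{y,d}\cap\fm=\fm_{y,d}$ and $z(b)\in\fm_{y,d}$. The lemma follows.
\end{proof}

The set $G\cdot x\cap\BB(M)$ is a finite union of $M$-orbits. Indeed, $G\cdot x$ meets each apartment in a closed discrete set, and the $M$-translates of a compact subset of one apartment cover $\BB(M)$. Choose representatives $y_i=g_ix$ that are standard for $M$. They are then standard for $G$. A superscript $M$ will indicate objects formed for $M$.

\begin{cor}\label{cor:homeo}
The maps $(b,mM_{y_i})\mapsto(b,mg_iG_x)$ define a homeomorphism over $B$
\[
\coprod_i\XX^M_\delta(y_i,d)\longrightarrow\XX_\gamma(x,d).
\]
\end{cor}

\begin{proof}
The map is continuous, and it is bijective by Lemma~\ref{lem:inM}. It is $\Lambda$-equivariant, so it is proper by Lemma~\ref{lem:bounded} applied to $M$ and to $G$.
\end{proof}

\begin{prop}\label{prop:descent}
Suppose $B$ is a ball and $\KK$ is an admissible sheaf on $\sV_{x,d}$. The pullback of $\KK_\gamma$ to $\XX^M_\delta(y_i,d)$ has a finite filtration with quotients of the form $\KK'_\delta$, where $\KK'$ is an $\sM_{y_i}$-equivariant sheaf on $\sV^M_{y_i,d}$ supported on the nilpotent cone.
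\end{prop}

\begin{proof}
Use $g_i$ to regard $\KK$ as a sheaf on $\sV_{y_i,d}$. It remains admissible, by Section~\ref{sec:buildings}. Let $\mathcal N$ be the nilpotent cone of $\sV^M_{y_i,d}$. For $(b,mM_{y_i})\in\XX^M_\delta(y_i,d)$, the reduction of $\Ad(m^{-1})\gamma(b)$ is $\gamma_d(b)+e'$, where $e'$ is the reduction of $\Ad(m^{-1})\delta(b)$. We have $e'\in\mathcal N$, either by Lemma~\ref{lem:depth} or because $\sM=\sT$ and $\delta=0$. So our sheaf is obtained from the pullback $\FF$ of $\KK$ under
\[
B\times\mathcal N\longrightarrow\sV_{y_i,d},\qquad(b,e')\mapsto\gamma_d(b)+e'.
\]

The sheaf $\FF$ is $\sM_{y_i}$-equivariant. It has a finite filtration whose quotients are the extensions by zero of its restrictions to the sets $B\times\OO'$, for $\OO'$ an orbit in $\mathcal N$. Fix $e'\in\OO'$. An equivariant sheaf on $B\times\OO'$ is the same as a sheaf on $B\times\{e'\}$ with an action of the component group of the stabilizer of $e'$. Since $\gamma_d(b)\in\sz^\circ$ for all $b$ and $\KK$ is admissible, $\FF$ is locally constant on $B\times\{e'\}$. As $B$ is a ball, it is constant there. Thus $\FF|_{B\times\OO'}$ is the pullback of an equivariant sheaf on $\OO'$. Let $\KK'$ be the extension by zero of this sheaf.
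\end{proof}

\section{Local constancy on root valuation strata}\label{sec:constancy}

\subsection{Moving along a ray}\label{sec:ray}
Suppose $\Phi\neq\emptyset$, $x\in X_*(\sA)\otimes\Q$ is standard, $r<d$ is rational, and $\OO$ is a nilpotent $\sG_x$-orbit in $\sV_{x,r}$. The torus $\sA$ is maximal in $\sG_x$. So we can choose $e\in\OO$ and a triple as in Section~\ref{sec:two} for which $\lambda\in X_*(\sA)$. We regard $e$ as an element of $\fg$ of $x$-degree $r$, and $\sC$ as a subgroup of $G_x$. For rational $\epsilon\geq0$ put
\[
x_\epsilon=x+\epsilon\lambda,\qquad r_\epsilon=r+2\epsilon.
\]
A vector of $x$-degree $s$ and $\lambda$-weight $k$ has $x_\epsilon$-degree $s+k\epsilon$. In particular $e$ has $x_\epsilon$-degree $r_\epsilon$, and the same triple serves for $\sV_{x_\epsilon,r_\epsilon}$. The automorphisms $\sigma_x$ and $\sigma_{x_\epsilon}$ agree on the centralizer of $\lambda$. So the centralizer of the triple in $\sG_{x_\epsilon}$ is the same subgroup $\sC$ of $G$ for all $\epsilon$. Define
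\[
Q_\epsilon=\sC\,G_{x_\epsilon,0^+},\qquad Z_\epsilon=e+\fg_{x_\epsilon,r_\epsilon^+},
\]
\[
\YY_\epsilon=\{(b,gQ_\epsilon)\in B\times G/Q_\epsilon\mid\Ad(g^{-1})\gamma(b)\in Z_\epsilon\}.
\]
The component group of $Q_\epsilon$ is $\pi_0(\sC)$. So a $\pi_0(\sC)$-module $L$ defines a local system $\LL$ on $\YY_\epsilon$.

Call $\epsilon$ \emph{critical} provided that some vector of $\lambda$-weight other than $0$ has $x_\epsilon$-degree $0$, or some vector of $\lambda$-weight other than $2$ has $x_\epsilon$-degree $r_\epsilon$. A bounded interval contains finitely many critical values. Choose rational numbers
\[
0=\epsilon_0<\epsilon_1<\dots<\epsilon_n=(d-r)/2
\]
that include all the critical values in this range. Write $x_j$ and $r_j$ for $x_{\epsilon_j}$ and $r_{\epsilon_j}$. The pair $(Q_\epsilon,Z_\epsilon)$ is constant for $\epsilon_j<\epsilon<\epsilon_{j+1}$. Let $\YY_j$ be the corresponding space. Let $\sU_j^\pm$, $\sV_j^\pm$, $q_j^\pm$, and $\LL_j^\pm$ be the objects of Section~\ref{sec:two} for $\sV_{x_j,r_j}$.

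The same space $\YY_j$ can be viewed from either end of its interval.

\begin{lemma}\label{lem:ray}
For $0\leq j<n$ there are maps over $B$
\[
\XX_\gamma(x_j,r_j)\xleftarrow{\ p^+\ }\YY_j\xrightarrow{\ p^-\ }\XX_\gamma(x_{j+1},r_{j+1})
\]
with the following properties.
\begin{enumerate}
\item The map $p^+$ is a locally closed embedding, and $p^+_!\LL=(q^+_{j\,!}\LL_j^+)_\gamma$.
\item We have $R^ip^-_!\LL=(R^iq^-_{j+1\,!}\LL^-_{j+1})_\gamma$ for all $i$.
\end{enumerate}
\end{lemma}

\begin{proof}
Take $\epsilon$ slightly greater than $\epsilon_j$ and compare degrees. We find
\[
Q_\epsilon=\sC\sU_j^+G_{x_j,0^+},\qquad Z_\epsilon=e+\sV_j^++\fg_{x_j,r_j^+}.
\]
Taking $\epsilon$ slightly less than $\epsilon_{j+1}$, we find
\[
Q_\epsilon=\sC\sU_{j+1}^-G_{x_{j+1},0^+},\qquad Z_\epsilon=e+\sV_{j+1}^-+\fg_{x_{j+1},r_{j+1}^+}.
\]
Thus $Q_\epsilon$ lies in both $G_{x_j}$ and $G_{x_{j+1}}$, and we let $p^\pm$ be the projections. The first display shows that the pullback of $p^+$ to the principal bundle $\tilde\XX$ is the base change of $q_j^+$ along the reduction map. The second shows the same for $p^-$ and $q^-_{j+1}$. In both cases the local systems correspond. The lemma now follows from base change for direct images with proper support and Lemma~\ref{lem:orbits}(1).
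\end{proof}

\subsection{The main theorem}

\begin{theorem}\label{thm:main}
Suppose $\gamma$ is a family in $\ft'_\rho$ over $B$, the point $x$ is standard, and $r\in\Q$. If $\KK$ is an admissible sheaf on $\sV_{x,r}$, then $\KK_\gamma$ is steady.
\end{theorem}

\begin{proof}
The assertion is local on $B$, so we assume that $B$ is a ball. We use induction on $|\Phi|$. If $\Phi=\emptyset$, then $\gamma=0$, and both the space and the sheaf are products with $B$. So suppose $\Phi\neq\emptyset$.

If $r>d$, then $\XX_\gamma(x,r)$ is empty. If $r=d$, apply Corollary~\ref{cor:homeo} and Proposition~\ref{prop:descent}. The sheaves $\KK'$ that occur there are admissible by Example~\ref{ex:adm}. Since the theorem holds for $\sM$, each $\KK'_\delta$ is steady. By (S1), so is $\KK_\gamma$.

Suppose $r<d$. By Lemma~\ref{lem:depth}, the sheaf $\KK_\gamma$ depends only on the restriction of $\KK$ to the nilpotent cone. Call a nilpotent orbit $\OO\subset\sV_{x,r}$ \emph{good} provided that $\KK_\gamma$ is steady whenever $\KK$ is the extension by zero of an equivariant sheaf on $\OO$. By (S1) it is enough to show that every nilpotent orbit is good, for all standard $x$ and all rational $r<d$.

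We do this by descending induction on $\dim(\sG\cdot e)$ for $e\in\OO$. Fix $(x,r,\OO)$ and assume that all orbits for which this dimension is larger are good, at every standard point and every level less than $d$. Use the notation of Section~\ref{sec:ray}, and let $\OO_j$ be the orbit of $e$ in $\sV_{x_j,r_j}$. We show that $\OO_j$ is good for $j=n-1,n-2,\dots,0$ in turn. Since $\OO_0=\OO$, this will finish the proof.

By Lemmas~\ref{lem:orbits}(1) and~\ref{lem:ray}(1), the orbit $\OO_j$ is good if $\LL$ is steady on $\YY_j$ for every $L$. By (S2) and Lemma~\ref{lem:ray}(2), it suffices to show that $(\KK^i)_\gamma$ is steady for every $i$, where $\KK^i=R^iq^-_{j+1\,!}\LL^-_{j+1}$.

If $j=n-1$, then $r_{j+1}=d$. The sheaf $\KK^i$ is admissible by Proposition~\ref{prop:adm}, and the theorem has been proved at level $d$.

If $j<n-1$, then $r_{j+1}<d$, so only the restriction of $\KK^i$ to the nilpotent cone matters. By Lemma~\ref{lem:orbits}(2), the stalks of this restriction vanish except on $\OO_{j+1}$ and on orbits of elements $e'$ with $\dim(\sG\cdot e')>\dim(\sG\cdot e)$. All of these orbits are good. Filtering by orbits and using (S1), we conclude that $(\KK^i)_\gamma$ is steady.
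\end{proof}

Suppose now that $P$ is a parahoric subgroup and $\gamma$ is a family in $\ft_\rho$. Let $\XX^P_\gamma\subset B\times G/P$ be the family of affine Springer fibers. We may assume $P=G_{x,0}$ with $x$ standard. The central component of $\gamma(b)$ lies in every parahoric subalgebra. So we may also assume that $\gamma$ takes values in $\ft'_\rho$. Then $\XX^P_\gamma\to\XX_\gamma(x,0)$ is a finite Galois covering with group $\pi_0(\sG_x)$.

\begin{cor}\label{cor:steady}
The constant sheaf $\Z$ on $\XX^P_\gamma$ is steady.
\end{cor}

\begin{proof}
Its direct image on $\XX_\gamma(x,0)$ is $\KK_\gamma$, where $\KK$ is the constant sheaf $\Z[\pi_0(\sG_x)]$ with its natural equivariant structure.
\end{proof}

\section{Homotopy types}\label{sec:homotopy}

\subsection{Simple connectivity}
We refine the argument with projective lines that Kazhdan and Lusztig \cite{KL} use to study connectedness. We will use the following fact twice. A proper surjection of analytic spaces with connected fibers is bijective on $\pi_0$ and surjective on $\pi_1$, because the pullback of a connected covering space is connected.

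\begin{lemma}\label{lem:sc}
For $\gamma\in\ft_\rho$, every connected component of $\XX^P_\gamma$ is simply connected.
\end{lemma}

\begin{proof}
We may assume $P=G_{x,0}$ and $\gamma\in\ft'_\rho$. The group $G_x/G_{x,0}$ acts freely on $\pi_0(G/G_{x,0})$ \cite[Theorem~0.1 and Appendix]{PR}. So $\XX^P_\gamma$ and $\XX_\gamma(x,0)$ have homeomorphic components. If $\Phi=\emptyset$, these spaces are discrete. If $d=0$, Corollary~\ref{cor:homeo} lets us replace $(G,\gamma)$ by $(M,\delta)$. So we may assume $d>0$. By Lemma~\ref{lem:depth}, all reductions of $\gamma$ at level $0$ are then nilpotent.

Let $I\subset P$ be an Iwahori subgroup. The map $\XX^I_\gamma\to\XX^P_\gamma$ is proper. Its fibers are Springer fibers of nilpotent elements, so they are nonempty and connected. Hence we may assume $P=I$.

Fix a component of $\XX^I_\gamma$. After conjugating $I$, we may assume that it contains the base point. The component of $G/I$ through the base point is the union of the cells $C_w=IwI/I$, for $w$ in the affine Weyl group. Put $Z_w=\XX^I_\gamma\cap C_w$. Suppose $w\neq1$. Choose a simple reflection $s$ with $ws<w$, and let $p\colon G/I\to G/P_s$ be the corresponding $\PP^1$-bundle.

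Suppose $iwI\in Z_w$ with $i\in I$. Then
\[
\Ad(i^{-1})\gamma\in\Lie(I)\cap\Ad(w)\Lie(I)\subset\Ad(ws)\Lie(I).
\]
So the fiber of $p$ through $iwI$ contains a second point $iwsI$ of $\XX^I_\gamma$. In semisimple rank one, a nilpotent element that lies in two Borel subalgebras is zero. Thus the whole fiber lies in $\XX^I_\gamma$.

It follows that the closure $\bar Z_w$ is a $\PP^1$-bundle over the projective variety $p(\bar Z_w)$. The closed subset $\partial Z_w=\bar Z_w\setminus Z_w$ meets each fiber in one point or contains it. By the fact above, $\partial Z_w\to\bar Z_w$ is bijective on $\pi_0$ and surjective on $\pi_1$. So the pair $(\bar Z_w,\partial Z_w)$ is $1$-connected, and it can be triangulated. Now attach the $Z_w$ to the base point in order of length. Up to homotopy, each step attaches only cells of dimension at least two. The union is therefore connected and simply connected.
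\end{proof}

\subsection{Constancy of the homotopy type}

\begin{theorem}\label{thm:homotopy}
Suppose $P$ is a parahoric subgroup and $\gamma$ is a family in $\ft_\rho$ over $B$. Each point of $B$ has arbitrarily small neighborhoods $U$ such that, for all $b\in U$, the inclusion of $\XX^P_{\gamma(b)}$ in $\XX^P_\gamma|_U$ is a $\Lambda$-equivariant homotopy equivalence. Consequently, the groups $H_i(\XX^P_{\gamma(b)},\Z)$ form local systems on $B$, and the affine Springer fibers in $G/P$ of any two elements of $\ft_\rho$ are $\Lambda$-equivariantly homotopy equivalent.
\end{theorem}

\begin{proof}
Write $\XX=\XX^P_\gamma$ and $\bar\XX=\Lambda\backslash\XX$. By Lemma~\ref{lem:bounded}, the map $\bar\pi\colon\bar\XX\to B$ is proper. Fix $b_0\in B$, and let $U$ be a small ball about $b_0$. By triangulation of the proper subanalytic function $|\bar\pi-b_0|^2$ \cite{Shi}, the inclusion $\bar\XX_{b_0}\subset\bar\XX_U$ is a homotopy equivalence.

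Let $\mathcal E$ be the local system on $\bar\XX$ with fiber $\Z[\Lambda]$ defined by the covering $\XX$. The direct image of $\Z$ with proper support under $\XX\to B$ is $R\bar\pi_*\mathcal E$. By Corollary~\ref{cor:steady}, its cohomology sheaves are constant on the ball $U$. So the restriction map
\[
H^*(\bar\XX_U,\mathcal E)\longrightarrow H^*(\bar\XX_b,\mathcal E)
\]
is an isomorphism for every $b\in U$.

Both $\bar\XX_b$ and $\bar\XX_U$ have the homotopy type of finite complexes. So the cone $C$ of $C_*(\XX_b)\to C_*(\XX_U)$ is a perfect complex of $\Z[\Lambda]$-modules. We have just shown that $R\!\operatorname{Hom}_{\Z[\Lambda]}(C,\Z[\Lambda])=0$. A perfect complex is its own double dual, so $C$ is acyclic. Thus $\XX_b\to\XX_U$ is an isomorphism on integral homology.

By Lemma~\ref{lem:sc}, the components of $\XX_b$ and of $\XX_U\simeq\XX_{b_0}$ are simply connected. Whitehead's theorem shows that $\XX_b\to\XX_U$ is a homotopy equivalence. Both spaces are free $\Lambda$-CW complexes, so it is an equivariant homotopy equivalence. The final assertion follows from Remark~\ref{rem:line}.
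\end{proof}

\section{Some consequences}\label{sec:apps}

\subsection{Invariants of a stratum}
Suppose $\OO\subset\sV_{x,r}$ is a nilpotent orbit. Let $\XX_\gamma(x,r,\OO)$ be the locally closed subset of $\XX_\gamma(x,r)$ on which the reduction lies in $\OO$. When $G$ is split, $x$ is hyperspecial, and $r=0$, the orbits for which it is nonempty are the \emph{reduction types} of $\gamma$ in the sense of Yun \cite{Yun}.

\begin{cor}
The compactly supported cohomology of $\XX_\gamma(x,r,\OO)$ is independent of $\gamma\in\ft'_\rho$. So are its dimension and whether it is empty. In particular, the set of reduction types is constant on $\ft'_\rho$.
\end{cor}

\begin{proof}
Apply Theorem~\ref{thm:main} to the extension by zero of the constant sheaf on $\OO$. A nonempty analytic space of dimension $m$ has $H_c^{2m}\neq0$ and no higher compactly supported cohomology.
\end{proof}

\begin{cor}
Suppose $G$ is split and $I$ is an Iwahori subgroup. The Springer representation of the affine Weyl group on $H^i_c(\XX^I_\gamma,\Q)$ is independent of $\gamma\in\ft_\rho$ up to isomorphism.
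\end{cor}

\begin{proof}
In Lusztig's construction \cite{Lus}, a simple reflection $s$ acts on the direct image of $\Q$ under $\XX^I_\gamma\to\XX^{P_s}_\gamma$. The action is pulled back from the Grothendieck--Springer resolution of the reductive quotient of $P_s$, so it is defined in families. The local systems of Corollary~\ref{cor:steady}, tensored with $\Q$, are thus local systems of representations.
\end{proof}

Suppose $\pi$ is a projective morphism to a smooth connected variety and all the $R^i\pi_*\Q$ are local systems. By Saito's theory they are then variations of mixed Hodge structure \cite[Theorem~3.27]{Sai}. So the mixed Hodge numbers of each cohomology group of the fibers are constant. Applying this to the families of Remark~\ref{rem:line} gives:

\begin{cor}
Suppose $T$ is anisotropic. The mixed Hodge numbers of $H^i(\XX^P_\gamma,\Q)$ are independent of $\gamma\in\ft_\rho$. In particular, this group is pure for one $\gamma\in\ft_\rho$ if and only if it is pure for all. \qed
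\end{cor}

\subsection{Plane curve singularities}
Suppose $f\in\C\{t,y\}$ defines a reduced curve germ of multiplicity $n$. Choose coordinates in which $t=0$ is not tangent to the curve. We may take $f$ to be a Weierstrass polynomial $\prod_{i=1}^n(y-y_i)$, where the $y_i$ are Puiseux series of positive valuation. Let $\sG=\GL_n$, and let $\sigma$ be conjugation by the permutation matrix for which $\gamma_f=\operatorname{diag}(y_1,\dots,y_n)$ lies in $\ft$. Then $G\cong\GL_n(K)$ and $T=(K[y]/(f))^\times$. The affine Springer fiber of $\gamma_f$ in the affine Grassmannian is the variety $\XX_f$ of fractional ideals of $\C[[t,y]]/(f)$. When $f$ is irreducible, each component of $\XX_f$ is a copy of the \emph{Jacobi factor} of the singularity.

The embedded topological type of $f$ determines the characteristic exponents of the branches and their orders of contact \cite[Chapters 4 and 5]{Wall}. Hence it determines the permutation $\sigma$ and the numbers $\nu(y_i-y_j)$, up to renumbering. So two germs of the same type give elements of the same set $\ft_\rho$, and Theorem~\ref{thm:homotopy} yields:

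\begin{cor}
The homotopy type of $\XX_f$ depends only on the embedded topological type of $f$. The same holds for the Jacobi factor of an irreducible germ. \qed
\end{cor}

Let $\Hilb^m(f)$ be the projective variety of ideals of colength $m$ in $\C[[t,y]]/(f)$. The conjecture of Oblomkov, Rasmussen, and Shende \cite{ORS} expresses its weight polynomial through the homology of the link of $f$, and so predicts that this polynomial is a topological invariant. For Euler characteristics the invariance follows from Maulik's theorem \cite{Mau}.

\begin{theorem}
The Betti numbers and the mixed Hodge numbers of $\Hilb^m(f)$ depend only on $m$ and the embedded topological type of $f$.
\end{theorem}

\begin{proof}
Join two germs of the same type by the family of Remark~\ref{rem:line}, and let $f_b\in\C[[t]][y]$ be the characteristic polynomial of its member at $b$. It suffices to show that $\Q$ is steady on the projective family $\Hilb^m(f_b)$. We may work over a small disc $B$ about a point $b_0$.

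We first pass to projective curves. Fix $N\geq m$ large, and then $D$ large. Consider the curves $y^n+\sum a_i(t)y^{n-i}=0$ with $\deg a_i\leq iD$ in the total space of $\OO_{\PP^1}(D)$. Let $C_b$ be the curve whose equation is the truncation of $f_b$ modulo $t^N$ plus $t^Ng$, for a fixed general $g$. By Newton's method, the roots of this equation again form a family in $\ft_\rho$. The punctual Hilbert schemes of colength at most $N$ are unchanged.

By Bertini's theorem, $C_{b_0}$ is smooth away from the origin. The discriminant vanishes to constant order at $t=0$. So, after shrinking $B$, all the $C_b$ are unramified over a fixed punctured disc and smooth away from the origin. Their normalizations $\tilde C_b$ therefore form a smooth proper family, and the curves $C_b\setminus\{0\}$ form a topologically trivial family. Each $C_b$ is integral: two components would have intersection number at least $D$, all of it at the origin, where it is bounded in terms of $\rho$.

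Next we show that $\Q$ is steady on the relative compactified Picard scheme $\overline\Pic(C/B)$. Let $\XX\to B$ be the family of varieties of fractional ideals of $C_b$ at the origin. Write $T=\Z^k\times T_0$, where $k$ is the number of branches and $T_0$ is the group of units of the normalized local ring. The group $T_0$ acts on $\XX$ through a finite-dimensional quotient. Line bundles on $\tilde C_b$ with formal trivializations along the $k$ branches form a $T_0$-torsor over $\Pic(\tilde C/B)$. Let $\mathcal Z\to\Pic(\tilde C/B)$ be the twist of $\XX$ by this torsor. Locally on $\Pic(\tilde C/B)$ it is the pullback of $\XX\to B$, and $\Pic(\tilde C/B)\to B$ is a disjoint union of proper submersions. By Corollary~\ref{cor:steady} and (S2), $\Q$ is steady on $\mathcal Z$.

Gluing a fractional ideal to a line bundle gives a continuous bijection $\Z^k\backslash\mathcal Z\to\overline\Pic(C/B)$. This is the product formula of Laumon \cite{Lau}. In each degree the source is proper over $B$ by Lemma~\ref{lem:bounded}, so the bijection is a homeomorphism. Let $p\colon\mathcal Z\to\Z^k\backslash\mathcal Z$ be the covering map. The Koszul complex of $\Z^k$ is a finite resolution of $\Q$ by finite sums of copies of $p_!\Q$. By (S1), $\Q$ is steady on $\overline\Pic(C/B)$.

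For large $j$, the relative Hilbert scheme $C^{[j]}$ is a projective bundle over the part of $\overline\Pic(C/B)$ of the corresponding degree \cite{AK}. So $\Q$ is steady on $C^{[j]}$ for large $j$.

To reach all $j$, let $S$ be the open set in our space of equations over which the curves are integral and the family is versal at every singular point. It contains the $C_b$, because $D$ is large. All relative Hilbert schemes over $S$ are smooth \cite{She}. The support theorem of Migliorini--Shende and Maulik--Yun \cite{MS,MY} then says that the direct image of $\Q$ from the $j$-th Hilbert scheme is a sum of shifts of intermediate extensions of local systems on the locus of smooth curves. By Macdonald's formula, these local systems are sums of exterior powers of $H^1$ of the curves, and every exterior power occurs when $j$ is large. By the previous paragraph, the intermediate extension of each exterior power pulls back to a complex on $B$ with locally constant cohomology. Hence $\Q$ is steady on $C^{[j]}$ for every $j$.

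Finally, $C_b^{[m]}$ is stratified by the products $\operatorname{Sym}^{m-j}(C_b\setminus\{0\})\times\Hilb^j(f_b)$ for $0\leq j\leq m$. By induction on $m$, the sheaf $\Q$ is steady on the strata with $j<m$. By (S1) it is steady on the remaining stratum $\Hilb^m(f_b)$.
\end{proof}

\end{document}
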